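\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\GL}{\mathrm{GL}}
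\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Bounded ramification and Iwasawa algebras]
{Bounded ramification and Iwasawa algebras of linear pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the Galois group of a $p$-extension of a local field of
residue characteristic $p$. Suppose that its inertia subgroup is infinite and
that the ramification subgroup $\Gamma^{(v)}$ is trivial for some $v$. We prove
that $\F_p[[\Gamma]]$ embeds in no Noetherian ring and contains non-zero
elements of arbitrarily small normalized rank. In characteristic $p$, if
$v\leqslant 2$, holomorphic differentials give explicit zero divisors over the
residue field. We realize such Galois groups inside every open subgroup of
$\SL_1(D)$, where $D$ is a non-commutative division algebra over $\F_q((z))$.
This settles the pro-$p$ Atiyah conjecture for torsion-free linear groups: a
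finitely generated torsion-free pro-$p$ group which is linear over a local
field satisfies the conjecture if and only if it is $p$-adic analytic. For odd
$p$ the same condition is equivalent to the absence of zero divisors in its
completed group algebras over all finite fields of characteristic $p$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\cK=k((t))$, where $k$ is a finite field of characteristic $p$. Let $\cG$
be the Galois group of the maximal $p$-extension of $\cK$ and let
$\{\cG^{(v)}\}$ be its ramification filtration in the upper numbering. The
pro-$p$ group $\cG$ is free, so the arithmetic of $\cK$ appears only in the
relations of the quotients $\cG/\cG^{(v)}$. Abrashkin found these relations
modulo $p$-th commutators \cite{Ab1, Ab2}, and in \cite{Ab4} he derived them
(for groups of period $p$) from deformations of a nilpotent Artin-Schreier
equation. In \cite{Ab3} he proved that they are invisible in small subgroups:
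every closed finitely generated subgroup of infinite index in $\cG/\cG^{(v)}$
is free. In particular, $\cG/\cG^{(v)}$ has no torsion.

Say that an extension with Galois group $\Gamma$ has \emph{bounded
ramification} if $\Gamma^{(v)}=1$ for some $v$. We ask what this condition
forces on the group $\Gamma$ as a whole, with no restriction on the nilpotence
class. The classical result here comes from Sen's theorem: over a $p$-adic
field, a $p$-adic analytic extension with bounded ramification has finite
inertia, cf.\ \cite{Sen} and \cite[Theorem 2.13]{CG}.

Our answer is given in terms of the Iwasawa algebra $\F_p[[\Gamma]]$. A matrix
over this algebra has a normalized rank, defined through the finite quotients
of $\Gamma$, cf.\ Sect.\,\ref{S1.1}. For a torsion-free pro-$p$ group $\Gamma$
there are two standard conjectures, cf.\ \cite[Conjecture 11.1]{JZ} and the
introduction to \cite{JSo}:
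\medskip

--- (Atiyah) all normalized ranks are integers;

--- (Kaplansky) the Iwasawa algebra has no zero divisors.
\medskip

They hold for $p$-adic analytic groups \cite{Hr, BLLS, AB}. They also hold for
residually torsion-free analytic groups, including free and infinite Demushkin
groups \cite{JSh}, and for finitely generated virtually free-by-$\Z_p$ groups
\cite{JSo}. The $p$-adic analytic pro-$p$ groups are those which are linear
over $p$-adic fields, and the natural next case is that of linear groups over
local fields of characteristic $p$. For discrete groups, counterexamples to the
zero divisor conjecture were found recently \cite{OA, Iv}. They do not decide
the pro-$p$ question, since a torsion-free group need not embed in a
torsion-free pro-$p$ group.

In this paper we prove the following results.
\medskip

A) Let $\Gamma$ be the Galois group of a $p$-extension of a local field of
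either characteristic, with bounded ramification and infinite inertia. Then
$\F_p[[\Gamma]]$ embeds in no Noetherian ring and has non-zero elements of
arbitrarily small rank (Theorem \ref{T3.1}).
\medskip

B) If $1<v\leqslant 2$ then $k[[\cG/\cG^{(v)}]]$ has zero divisors
(Corollary \ref{C3.4}).
\medskip

C) Let $D$ be a non-commutative central division algebra over $\F_q((z))$.
Every open subgroup of $\SL_1(D)$ contains a Galois group as in A)
(Theorem \ref{T4.1}).
\medskip

D) A finitely generated torsion-free pro-$p$ group which is linear over a local
field satisfies the Atiyah conjecture \emph{if and only if} it is $p$-adic
analytic. For odd $p$ the same is true for the Kaplansky conjecture, taken over
all finite coefficient fields of characteristic $p$ (Theorem \ref{T5.2}).
\medskip

Thus the known positive results for torsion-free linear groups cannot be
extended at all. In particular, both conjectures fail for classical, finitely
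presented groups, cf.\ Corollary \ref{C5.5}. For $p\geqslant 5$ we also show
that the integrality of ranks fails with coefficients of characteristic $0$.

The argument runs as follows.
\medskip

a) A $p$-extension of $\cK$ extends canonically to a tower of \'etale covers of
the affine line. If the ramification is bounded, the genus in this tower grows
at most linearly with the degree.
\medskip

b) For a real $s\geqslant 0$ consider the differentials whose pole at infinity
has normalized order at most $s$. The trace maps between these spaces are
surjective.
\medskip

c) Restrict these differentials to a fibre of the tower and pass to the limit.
This gives submodules $C(s)$ of a free $k[[\Gamma]]$-module of finite rank, and
their dimension grows continuously with $s$.
\medskip

d) By the residue theorem $C(s)$ and $C(s')$ are orthogonal when $s+s'$ is
below a critical value. By counting dimensions they are not orthogonal above
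it. This gives A) and B).
\medskip

e) For C) we use the Artin-Schreier equation $\sigma Y=(1+t^{-1}T)Y$ in a ring
of twisted power series, and bound its ramification by deforming $t$.
\medskip

f) Pink's theorem on compact linear groups \cite{Pi} reduces D) to C).
\medskip

Several of these ingredients have a history. Step a) is due to Harbater, Katz
and Gabber \cite{Hb, Ka}. At a finite level the modules in c) are Goppa codes
and d) is their usual duality. Self-orthogonal codes on Galois towers were
studied by Stichtenoth \cite{St}. Limits of cohomology under traces in totally
ramified towers are used by Cais \cite{Ca}. Coverings with Galois group in a
local division algebra go back to Drinfeld \cite{Dr}, and the constant in our
estimate \eqref{E4.2} also occurs for the towers of \cite{BBGS}. So we claim no
novelty for the equation in e), but we prove everything that we need about it.
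The way we bound its ramification is a variant of the deformation method of
\cite{Ab1, Ab4}, in a form close to \cite{AS}.
\medskip

{\bf Notation.} Local fields are non-archimedean, with finite residue field of
characteristic $p$. The ramification subgroups are numbered as in
\cite[Ch.\,IV]{Se}. We write $\ord$ for the valuation on an algebraic closure
of the base field, normalized by the value $1$ on a uniformizer of the base
field. Finite generation and finite presentation are meant in the category of
pro-$p$ groups.

\section{Preliminaries} \label{S1}

\subsection{Normalized ranks} \label{S1.1}

Let $\Gamma$ be a pro-$p$ group, $k$ a finite field of characteristic $p$, and
$A$ an $m\times n$ matrix over $k[[\Gamma]]$. For an open normal subgroup $U$
of $\Gamma$ set
$$\rk_U(A)=\frac{\dim_k\bigl(k[\Gamma/U]^m\cdot A\bigr)}{(\Gamma:U)}\,,
\qquad \rk(A)=\sup_U\,\rk_U(A)\,.$$
For matrices over $W(k)[[\Gamma]]$ define $\rk_U$ in the same way, using ranks
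of $W(k)$-modules. The following facts are standard, cf.\ \cite{BLLS}.

\begin{Lem} \label{L1.1}
{\rm a)} For matrices over $k[[\Gamma]]$, if $V\subset U$ then
$\rk_V(A)\geqslant\rk_U(A)$. So $\rk(A)=\lim_U\rk_U(A)$, and $\rk(A)>0$ if
$A\ne 0$.

{\rm b)} Suppose $\Gamma$ is a closed subgroup of a pro-$p$ group $\Gamma'$ and
$U'$ is open and normal in $\Gamma'$. Then $\rk_{U'}(A)$, computed in
$\Gamma'$, equals $\rk_{U'\cap\Gamma}(A)$, computed in $\Gamma$. This holds
over both $k$ and $W(k)$.
\end{Lem}

\begin{proof}
a) We may assume that $U/V$ is generated by a central element $\gamma$ of order
$p$. The powers of $\gamma-1$ filter $k[\Gamma/V]$ by ideals, with $p$
quotients isomorphic to the bimodule $k[\Gamma/U]$. The rank of a filtered
linear map is at least the rank of its graded map.

b) The group ring of a finite group is free over the group ring of a subgroup.
\end{proof}

\subsection{The invariant $d(L/K)$} \label{S1.2}

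Let $K$ be a local field and $L/K$ a Galois $p$-extension with group $\Gamma$.
The letter $E$ always denotes a finite Galois subextension of $L/K$. We write
$\Gamma_E$ for its Galois group, $e_E$ for its ramification index and $d_E$ for
the value of $\ord$ on its different. By \cite[Ch.\,IV, \S\S 1,\,3]{Se},
\begin{equation} \label{E1.1}
d_E=\int_{-1}^{\infty}\Bigl(1-\frac{1}{|\Gamma_E^{(u)}|}\Bigr)\,du\,.
\end{equation}
Set $d(L/K)=\sup_E d_E$.

\begin{Lem} \label{L1.2}
{\rm a)} The extension $L/K$ has bounded ramification if and only if
$d(L/K)<\infty$. If $\Gamma^{(v)}=1$ then $d(L/K)\leqslant v+1$.

{\rm b)} If $\Gamma$ is torsion-free and $L/K$ is ramified then the inertia
subgroup is infinite and $d(L/K)>2$.
\end{Lem}

\begin{proof}
Part a) follows from \eqref{E1.1}, because the integrand lies in $[1/2,1)$
whenever it is not zero.

In b) the inertia subgroup is $\Gamma^{(1)}$, since $\Gamma$ is a pro-$p$
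group. Its quotient by the closure of $\bigcup_{u>1}\Gamma^{(u)}$ is killed by
$p$. So $\Gamma^{(u)}\ne 1$ for some $u>1$. This subgroup is infinite, and
\eqref{E1.1} gives $d(L/K)\geqslant u+1$.
\end{proof}

\subsection{The curves $X_E$} \label{S1.3}

Let $\cK=k((t))$ and $x=t^{-1}$. The natural map from $\cG$ to the maximal
pro-$p$ quotient of $\pi_1(\Spec k[x])$ is an isomorphism \cite{Hb, Ka}.
Indeed, by Artin-Schreier theory both pro-$p$ groups are free, and the map is
bijective on $H^1(-,\F_p)$ because $y\mapsto y^p-y$ is bijective on $tk[[t]]$.

So each finite Galois $p$-extension $E/\cK$ contains a finite \'etale Galois
$k[x]$-algebra $R_E$ with group $\Gamma_E$ such that
$R_E\otimes_{k[x]}\cK=E$. Every connected \'etale Galois $p$-cover of
$\Spec k[x]$ arises in this way. If $E\subset E'$ then $R_E=R_{E'}\cap E$. In
particular, $R_E$ contains the residue field $k_E\subset E$.

Let $X_E$ be the smooth projective model of $\Spec R_E$. It has a single point
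$\infty$ outside $\Spec R_E$, and its field of constants is $k_E$. Therefore
\begin{equation} \label{E1.2}
\ord(f)\leqslant 0\quad\text{for all non-zero } f\in R_E\,.
\end{equation}
The divisor of $dx$ on $X_E$ is $e_E(d_E-2)\infty$. So the genus $g_E$ of $X_E$
satisfies
\begin{equation} \label{E1.3}
2g_E-2=e_E(d_E-2)\,.
\end{equation}

\section{The modules $C(s)$} \label{S2}

In this section $L/\cK$ is a Galois $p$-extension with group $\Gamma$, bounded
ramification and infinite inertia. Set
$$\Lambda=k[[\Gamma]]\,,\qquad \chi=d(L/\cK)-2\,.$$
Limits over $E$ are taken along the finite Galois subextensions of $L$. We have
$e_E\to\infty$ and $d_E-2\to\chi$. Also $d_E-2<\chi$ for all $E$, because $L/E$
is ramified.

\subsection{The spaces $\cN_E(s)$} \label{S2.1}

For a real $s\geqslant 0$ let $s_E$ be the least element of $e_E^{-1}\Z$ such
that $s_E\geqslant s$.

\begin{definition}
$\cN_E(s)=\{f\in R_E\ |\ \ord(f)\geqslant 2-d_E-s_E\}$.
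\end{definition}

This space is stable under $\Gamma$, and
$\cN_E(s)\,dx=H^0(X_E,\Omega^1(e_Es_E\infty))$. By the Riemann-Roch theorem and
\eqref{E1.3}, we have $\dim_{k_E}\cN_E(0)=g_E$ and
\begin{equation} \label{E2.1}
\dim_k\cN_E(s)=[E:\cK]\,\Bigl(\frac{d_E-2}{2}+s_E\Bigr)\quad\text{if } s>0\,.
\end{equation}

Let $\fa_E(s)=\{y\in E\ |\ \ord(y)\geqslant s\}$. For $f,y\in E$ set
$$\langle f,y\rangle_E=\Res_{t=0}\bigl(\Tr_{E/\cK}(fy)\,dx\bigr)\in k\,.$$
Then $\cN_E(s)$ is the set of all $f\in R_E$ such that
$\langle f,\fa_E(s)\rangle_E=0$. By Serre duality, this pairing identifies
$\cN_E(s)$ with the $k$-dual of
$$H_E(s):=E/(R_E+\fa_E(s))=H^1(X_E,\cO(-e_Es_E\infty))\,.$$

\begin{Prop} \label{P2.1}
If $E\subset E'$ and $s\geqslant 0$ then $\Tr_{E'/E}\,\cN_{E'}(s)=\cN_E(s)$.
\end{Prop}

\begin{proof}
For $f\in E'$ and $y\in E$ we have
$\langle\Tr_{E'/E}f,y\rangle_E=\langle f,y\rangle_{E'}$. Also
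$\fa_E(s)=\fa_{E'}(s)\cap E$. So the trace maps $\cN_{E'}(s)$ to $\cN_E(s)$,
and it is the transpose of the natural map $H_E(s)\to H_{E'}(s)$. We must show
that the latter map is injective.

Suppose $y\in E$ and $y=f+u$ with $f\in R_{E'}$ and $u\in\fa_{E'}(s)$. We may
assume that $\ord(u)>0$. This is automatic if $s>0$, and if $s=0$ we move the
constant term of $u$ into $f$. For $g\in\Gal(E'/E)$ the element $gf-f=u-gu$
lies in $R_{E'}$ and has positive valuation. By \eqref{E1.2} it is zero. Hence
$f\in R_E$ and $u\in\fa_E(s)$.
\end{proof}

\subsection{The module $P$ and the form $h$} \label{S2.2}

Fix $r\in\N$ such that $r\geqslant\chi$, and set $P_E=R_E/x^rR_E$. Since $R_E$
is a Galois extension of $k[x]$, it is projective over $k[x][\Gamma_E]$. So
$P_E$ is projective over the local ring $k[\Gamma_E]$, and hence free of rank
$r$. For the same reason, if $E\subset E'$ then the trace identifies $P_E$ with
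the coinvariants of $\Gal(E'/E)$ in $P_{E'}$.

Let $P=\varprojlim P_E$, the limit being taken with respect to the traces. Lift
a $k$-basis of $P_{\cK}=k[x]/x^r$ to $P$. By Nakayama's lemma its image
generates each $P_E$, so this image is a basis of $P_E$ over $k[\Gamma_E]$. We
use it to identify $P$ with the left module of rows $\Lambda^r$.

For $f,f'\in P_E$ let $(f,f')_E$ be the coefficient of $x^{r-1}$ in
$\Tr_{E/\cK}(ff')$. This $k$-bilinear form is $\Gamma$-invariant. It is
non-degenerate because $R_E$ is \'etale over $k[x]$. Set
$$h_E(f,f')=\sum_{g\in\Gamma_E}(f,gf')_E\;g\ \in\ k[\Gamma_E]\,.$$
If $E\subset E'$ and $f,f'\in P_{E'}$ then
$$\sum_{u\in\Gal(E'/E)}(f,guf')_{E'}=(\Tr_{E'/E}f,\,g\Tr_{E'/E}f')_E\,.$$
So the maps $h_E$ are compatible and define $h:P\times P\to\Lambda$.

Let $\lambda\mapsto\lambda^*$ be the $k$-linear anti-automorphism of $\Lambda$
induced by $g\mapsto g^{-1}$. Then
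$h(\lambda f,\mu f')=\lambda\,h(f,f')\,\mu^*$. In coordinates,
\begin{equation} \label{E2.2}
h(a,b)=a\,H\,b^*\qquad (a,b\in\Lambda^r)\,,
\end{equation}
where $b^*$ is the column with entries $b_i^*$. The $r\times r$ matrix $H$ is
invertible, since its reduction modulo the augmentation ideal is the Gram
matrix of $(\ ,\ )_{\cK}$.

\subsection{Orthogonality relations} \label{S2.3}

\begin{definition}
$C_E(s)$ is the image of $\cN_E(s)$ in $P_E$, and
$C(s)=\varprojlim C_E(s)\subset P$.
\end{definition}

The $C(s)$ form an increasing family of closed $\Lambda$-submodules of $P$. By
Prop.\,\ref{P2.1} all projections $C(s)\to C_E(s)$ are surjective. Set
$\tau=r-\chi$.

\begin{Prop} \label{P2.2}
Let $s,s'\geqslant 0$.

{\rm a)} If $0<s<\tau$ then $\dim_kC_E(s)/[E:\cK]\to s+\chi/2$.

{\rm b)} If $\chi>0$ then $C(0)\ne 0$.

{\rm c)} If $s+s'<\tau$, or if $s=s'=0$, then $h(C(s),C(s'))=0$.

{\rm d)} If $0<s,s'<\tau$ and $s+s'>\tau$ then $h(C(s),C(s'))\ne 0$.
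\end{Prop}

\begin{proof}
By \eqref{E1.2} the non-zero elements of $x^rR_E$ have valuation
$\leqslant -r$. So the map $\cN_E(s)\to P_E$ is injective whenever
$d_E-2+s_E<r$.

a) This inequality holds for all large $E$. Now apply \eqref{E2.1}.

b) For $s=0$ the inequality holds for all $E$, because
$d_E-2<\chi\leqslant r$. By \eqref{E1.3} we have $g_E>0$ for large $E$, and
then $C_E(0)\ne 0$.

c) Let $f\in\cN_E(s)$ and $f'\in\cN_E(s')$. Then
$(f,f')_E=-\langle f,x^{-r}f'\rangle_E$. For large $E$ we have
$$\ord(x^{-r}f')\geqslant r-(d_E-2)-s'_E>\tau-s'_E\geqslant s\,.$$
So $x^{-r}f'\in\fa_E(s)$ and $(f,f')_E=0$. Since $\cN_E(s')$ is stable under
$\Gamma$, this gives $h_E(f,f')=0$.

d) By a), for large $E$ the sum of the dimensions of $C_E(s)$ and $C_E(s')$
exceeds $r[E:\cK]=\dim_kP_E$. These subspaces therefore cannot be orthogonal
for the non-degenerate form $(\ ,\ )_E$.
\end{proof}

\section{Application to Iwasawa algebras} \label{S3}

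\subsection{Statement of the results} \label{S3.1}

\begin{Thm} \label{T3.1}
Let $K$ be a local field of characteristic $0$ or $p$. Let $L/K$ be a Galois
$p$-extension with group $\Gamma$, bounded ramification and infinite inertia.
Then:

{\rm a)} $\F_p[[\Gamma]]$ is not a subring of a left or right Noetherian ring;
in particular, it does not embed in a skew field;

{\rm b)} for any $\varepsilon>0$ there is $a\in\F_p[[\Gamma]]$ such that
$0<\rk(a)<\varepsilon$; in particular, the ranks of matrices over
$\F_p[[\Gamma]]$ are dense in $[0,\infty)$.
\end{Thm}

\begin{Thm} \label{T3.2}
Suppose, in addition, that $K=k((t))$, and let $d=d(L/K)$.

{\rm a)} If $2<d\leqslant 3$ then $k[[\Gamma]]$ has zero divisors.

{\rm b)} If $d>2$ and $L/K$ is totally ramified then there is
$a\in W(k)[[\Gamma]]$ such that
$$0<\liminf_U\,\rk_U(a)\leqslant\limsup_U\,\rk_U(a)\leqslant d-2\,.$$
\end{Thm}

The Iwasawa algebra of a $p$-adic analytic pro-$p$ group is Noetherian. So
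Theorem \ref{T3.1}\,a) contains the consequence of Sen's theorem recalled in
the Introduction. The proofs occupy Sect.\,\ref{S3.2}--\ref{S3.5}.

\subsection{Reduction to characteristic $p$} \label{S3.2}

Suppose $\operatorname{char}K=0$ and $\Gamma^{(v)}=1$ with $v>0$. Let $G_K$ be
the absolute Galois group of $K$. Choose a totally ramified $\Z_p$-extension
$K_\infty/K$. By class field theory all subgroups $G_{K_\infty}G_K^{(u)}$ are
open in $G_K$. So $K_\infty/K$ has a field of norms $\cK\simeq k((t))$. There
is an identification $G_{\cK}=G_{K_\infty}$ under which
$$G_{\cK}^{(\psi(u))}=G_{K_\infty}\cap G_K^{(u)}\qquad (u\geqslant 0)\,,$$
where $\psi$ is the inverse Herbrand function of $K_\infty/K$, cf.\
\cite[Sect.\,3]{Wi}.

Let $\Gamma'$ be the image of $G_{\cK}$ in $\Gamma$. As a Galois group over
$\cK$, it has bounded ramification. Its inertia subgroup is the image of
$(G_{K_\infty}G_K^{(v)})\cap G_K^{(0)}$. This image is open in $\Gamma^{(0)}$,
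so it is infinite. By Lemma \ref{L1.1}\,b), Theorem \ref{T3.1} for $\Gamma'$
implies it for $\Gamma$.

From now on $K=\cK$ and we use the notation of Sect.\,\ref{S2}.

\subsection{Proof of Theorem \ref{T3.1}} \label{S3.3}

Take $r>\chi$, so that $\tau>0$.

a) Suppose $\F_p[[\Gamma]]\subset S_0$, where $S_0$ is left Noetherian. Then
$\Lambda$ is contained in the left Noetherian ring $S=k\otimes_{\F_p}S_0$.

Choose $0<s_0<s_1<s_2<\dots<\tau$. For $i\geqslant 1$ set
$s'_i=\tau-(s_{i-1}+s_i)/2$. Then $s_i+s_i'>\tau$, while $s_j+s'_i<\tau$ for
$j<i$. By Prop.\,\ref{P2.2}\,c), d) and \eqref{E2.2} there are rows
$a_i\in C(s_i)$ and $b_i\in C(s'_i)$ such that
$$a_iHb_i^*\ne 0\,,\qquad a_jHb_i^*=0\quad\text{for } j<i\,.$$
Hence $a_i\notin Sa_1+\dots+Sa_{i-1}$ for all $i$. This is impossible in the
Noetherian module $S^r$. The right Noetherian case follows, because
$\F_p[[\Gamma]]$ is isomorphic to its opposite ring.

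b) Let $0<\delta<\tau/2$. By Prop.\,\ref{P2.2}\,d) there are
$f\in C(\tau/2+\delta)$ and $f'\in C(\tau/2)$ such that $c:=h(f,f')\ne 0$. On
$k[\Gamma_E]$ the multiplication by $c$ is the map
$\lambda\mapsto\lambda c=h_E(\lambda f,f')$. By Prop.\,\ref{P2.2}\,c) it
factors through
$$C_E(\tau/2+\delta)\,/\,C_E(\tau/2-\delta)\,.$$
Now Prop.\,\ref{P2.2}\,a) gives $\rk(c)\leqslant 2\delta$.

Let $a\in\F_p[[\Gamma]]$ be a non-zero coordinate of $c$ with respect to an
$\F_p$-basis of $k$. It is a $k$-linear combination of the conjugates of $c$
under $\Gal(k/\F_p)$, and all these conjugates have the same rank. The rank is
subadditive and does not change under extension of the coefficient field. So
$0<\rk(a)\leqslant 2\delta\,[k:\F_p]$. Finally, the diagonal matrices with
entries $a$ have ranks $n\rk(a)$, $n\in\N$, which gives the density. \qed

\subsection{Proof of Theorem \ref{T3.2}\,a)} \label{S3.4}

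Here $0<\chi\leqslant 1$, so we can take $r=1$. Then $P=\Lambda$ and $H$ is a
unit of $\Lambda$. By Prop.\,\ref{P2.2}\,b) there is a non-zero $a\in C(0)$. By
Prop.\,\ref{P2.2}\,c),
$$a\cdot Ha^*=0\,,$$
and both factors are non-zero. \qed

\begin{remark}
Suppose the point $x=0$ splits completely in all the $X_E$, as it will in
Sect.\,\ref{S4}. Choose compatible points $o_E$ above it. Their characteristic
functions give a basis of $P$ for which $H=1$. So every non-zero
trace-compatible system of holomorphic differentials $f_E\,dx$ gives a non-zero
element
$$a=\lim_E\sum_{g\in\Gamma_E}(g^{-1}f_E)(o_E)\,g\qquad\text{with}\qquad
aa^*=0\,.$$
\end{remark}

\subsection{Proof of Theorem \ref{T3.2}\,b)} \label{S3.5}

Now all curves $X_E$ are geometrically connected over $k$, and $\infty$ is a
rational point fixed by $\Gamma$. Let $J_E$ be the Jacobian of $X_E$ and $M_E$
the covariant Dieudonn\'e module of its $p$-divisible group. This is a free
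$W(k)$-module of rank $2g_E$ with an action of $\Gamma_E$.

For $E\subset E'$ the pull-back and the norm give equivariant maps
$\iota:M_E\to M_{E'}$ and $\nu:M_{E'}\to M_E$. They satisfy
$\iota\nu=\sum_{u\in\Gal(E'/E)}u$.

\begin{Lem} \label{L3.3}
The map $\nu$ is surjective, and $\iota$ is a split injection of
$W(k)$-modules.
\end{Lem}

\begin{proof}
The two maps are transposes of each other with respect to the principal
polarizations. So it is enough to show that $J_E\to J_{E'}$ is a closed
immersion, i.e.\ that its scheme-theoretic kernel is trivial.

Let $S$ be a $k$-algebra. Let $\mathcal M$ be a line bundle on
$X_E\otimes_kS$, trivialized along $\infty$, whose pull-back to
$X_{E'}\otimes_kS$ is trivial. The global functions on $X_{E'}\otimes_kS$ are
the elements of $S$. So the pull-back has a unique nowhere vanishing section
which equals $1$ along $\infty$. Since $\Gal(E'/E)$ fixes $\infty$, this
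section is invariant. Taking invariants commutes with the flat base change
$k\to S$, so the section descends and trivializes $\mathcal M$.
\end{proof}

Since $d>2$, there is $E_0$ with $g_{E_0}>0$. By the lemma we can choose
$m_E\in M_E$ and linear forms $\ell_E:M_E\to W(k)$ such that
$$\nu(m_{E'})=m_E\,,\qquad \ell_{E'}\circ\iota=\ell_E\,,\qquad
\ell_{E_0}(m_{E_0})=1\,.$$
Set $a_E=\sum_{g\in\Gamma_E}\ell_E(g^{-1}m_E)\,g$. By the formula for
$\iota\nu$ these elements are compatible, so they define
$a\in W(k)[[\Gamma]]$.

For $\lambda\in W(k)[\Gamma_E]$ we have
$\lambda a_E=\sum_g\ell_E(g^{-1}\lambda m_E)\,g$. So the multiplication by
$a_E$ factors through $M_E$. For $U=\Gal(L/E)$ this and \eqref{E1.3} give
$$\rk_U(a)\leqslant\frac{2g_E}{[E:\cK]}=d_E-2+\frac{2}{[E:\cK]}\,,$$
which proves the upper bound. On the other hand, $\bar a=a\bmod p$ is not zero
and $\rk_U(a)\geqslant\rk_U(\bar a)$. The lower bound now follows from Lemma
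\ref{L1.1}\,a). \qed

\subsection{The groups $\cG/\cG^{(v)}$} \label{S3.6}

\begin{Cor} \label{C3.4}
Let $v>1$. The finitely generated torsion-free pro-$p$ group
$\Gamma=\cG/\cG^{(v)}$ satisfies the conclusions of Theorem \ref{T3.1}. If
$v\leqslant 2$ then $k[[\Gamma]]$ has zero divisors.
\end{Cor}

\begin{proof}
The group is finitely generated by class field theory and torsion-free by
\cite{Ab3}. The corresponding extension is ramified, because it contains the
roots of $y^p-y=t^{-1}$. By Lemma \ref{L1.2} its inertia subgroup is infinite
and $2<d\leqslant v+1$. Apply Theorems \ref{T3.1} and \ref{T3.2}\,a).
\end{proof}

For $k=\F_p$ and $1<v\leqslant 2$ this group has two generators. By Deligne's
theorem on close local fields \cite{De}, the groups with $v\leqslant 2$ also
occur as the corresponding quotients for every $p$-adic field with residue
field $k$ and absolute ramification index at least $2$.

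\section{Construction of Galois groups inside $\SL_1(D)$} \label{S4}

\subsection{The Artin-Schreier equation} \label{S4.1}

Let $D$ be a central division algebra of degree $N\geqslant 2$ over
$\F_q((z))$, where $q$ is a power of $p$. Set $Q=q^N$ and $k=\F_Q$. Then $D$ is
the ring of twisted Laurent series $k((\Pi))$ with $\Pi^N=z$ and
$\Pi c=c^{q^{j_0}}\Pi$ for $c\in k$, where $j_0$ is prime to $N$. Let
$\cO_D=k[[\Pi]]$. The pro-$p$ group $1+\Pi\cO_D$ is torsion-free, because
$(1+u)^p=1+u^p$. As usual, $\SL_1(D)$ is the kernel of the reduced norm $\Nrd$.

Fix $j$ with $0<j<N$ and set $\theta=q^j$. For a commutative $k$-algebra $B$
consider the ring of power series $\sum_{n\geqslant 0}b_nT^n$ over $B$ with the
rule $Tb=b^{\theta}T$. Let $\bU(B)$ be the group of the series with $b_0=1$.
Let $\sigma$ be the ring endomorphism which raises all coefficients to the
$Q$-th power.

For any $m\in\N$ with $mj_0\equiv j\bmod N$, the substitution $T=\Pi^m$ embeds
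$\bU(k)$ in $1+\Pi^m\cO_D$. Note that $m$ can be taken arbitrarily large.

Let $\cK=k((t))$, $x=t^{-1}$ and $\be=1+xT\in\bU(\cK)$. Choose
$Y=\sum y_nT^n\in\bU(\cK_{sep})$ such that $\sigma Y=\be Y$. Explicitly,
\begin{equation} \label{E4.1}
y_0=1\,,\qquad y_n^Q-y_n=x\,y_{n-1}^{\theta}\quad (n\geqslant 1)\,.
\end{equation}
Then $\rho(g)=Y^{-1}g(Y)$ is a continuous homomorphism from
$\Gal(\cK_{sep}/\cK)$ to $\bU(k)$. It identifies the Galois group of
$L=\cK(y_1,y_2,\dots)$ with a closed subgroup $\Gamma$ of $\bU(k)$. The fields
$E_n=\cK(y_1,\dots,y_n)$ are Galois over $\cK$.

\subsection{Statement of the result} \label{S4.2}

\begin{Thm} \label{T4.1}
The extension $L/\cK$ is infinite and totally ramified, and
\begin{equation} \label{E4.2}
2<d(L/\cK)\leqslant 2+\frac{1}{q^{j}-1}+\frac{1}{q^{N-j}-1}\,.
\end{equation}
Each embedding $T=\Pi^m$ as above takes $\Gamma$ into
$\SL_1(D)\cap(1+\Pi^m\cO_D)$. In particular, every open subgroup of $\SL_1(D)$
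contains a copy of $\Gamma$.
\end{Thm}

We prove this in Sect.\,\ref{S4.3}--\ref{S4.6}.

\subsection{The coefficients of $Y$ and $Y^{-1}$} \label{S4.3}

By \eqref{E4.1} and induction, $Q\ord(y_n)=-1+\theta\ord(y_{n-1})$. Therefore
\begin{equation} \label{E4.3}
\ord(y_n)=-\frac{1}{Q}\sum_{0\leqslant i<n}(\theta/Q)^i>-\frac{1}{Q-\theta}\,.
\end{equation}
Let $Y^{-1}=\sum u_nT^n$. The identity $\sigma(Y^{-1})\,\be=Y^{-1}$ means that
$u_n^Q-u_n=-u_{n-1}^Qx^{\theta^{n-1}}$ for $n\geqslant 1$. Again by induction,
\begin{equation} \label{E4.4}
\ord(u_n^Q)=-\frac{\theta^n-1}{\theta-1}>-\frac{\theta^n}{\theta-1}\,.
\end{equation}

\subsection{Deformation of $Y$} \label{S4.4}

Set
$$v_0=1+\frac{1}{\theta-1}+\frac{\theta}{Q-\theta}
=1+\frac{1}{q^j-1}+\frac{1}{q^{N-j}-1}\,.$$
Let $\mathbf C$ be the completion of an algebraic closure of $\cK$, and choose
$\epsilon\in\mathbf C$ with $\ord(\epsilon)=v_0$. Let
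$\mathbf C\langle w\rangle$ be the Tate algebra in one variable. Extend $\ord$
to it as the Gauss valuation, i.e.\ the minimum of the valuations of the
coefficients. Set $x'=x(1+\epsilon w)$ and $\be'=1+x'T$.

\begin{Prop} \label{P4.2}
There is $Y'\in\bU(\mathbf C\langle w\rangle)$ such that $\sigma Y'=\be'Y'$ and
$Y'|_{w=0}=Y$.
\end{Prop}

\begin{proof}
Consider the element
$$Z=\sigma(Y)^{-1}\be'\,Y=1+\sum_{a,b\geqslant 0}
u_a^Q\,\bigl(\epsilon\,x\,y_b^{\theta}\,w\bigr)^{\theta^a}\,T^{a+b+1}\,.$$
By \eqref{E4.3} and \eqref{E4.4}, the coefficient of the term with indices
$a,b$ has valuation greater than
$$\theta^a\Bigl(-\frac{1}{\theta-1}+v_0-1-\frac{\theta}{Q-\theta}\Bigr)=0\,.$$
So each coefficient of $Z-1$ is a polynomial in $w$ of positive valuation and
without constant term. Therefore the product
$$V=Z^{-1}\cdot\sigma(Z)^{-1}\cdot\sigma^2(Z)^{-1}\cdots$$
converges coefficientwise in $\bU(\mathbf C\langle w\rangle)$. It satisfies
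$\sigma V=ZV$ and $V|_{w=0}=1$. Take $Y'=YV$. Then
$\sigma Y'=\sigma(Y)ZV=\be'Y'$.
\end{proof}

\subsection{Estimate of the different} \label{S4.5}

Let $E=E_n$. Let $A_n$ be the $k[x]$-algebra defined by the first $n$ equations
\eqref{E4.1}. It is a finite \'etale torsor under the $p$-group
$\bU(k)\bmod T^{n+1}$. Its image $k[x,y_1,\dots,y_n]\subset E$ is one of its
direct factors, so it is a connected \'etale Galois $p$-cover of $k[x]$. By
Sect.\,\ref{S1.3} this image is $R_E$.

The coefficients of $Y'$ define a $k$-algebra homomorphism
$A_n\to\mathbf C\langle w\rangle$ with $x\mapsto x'$. The target is a domain,
so this homomorphism factors through a single connected direct factor of $A_n$.
Setting $w=0$ shows that this factor is $R_E$. We obtain
$$\eta:R_E\longrightarrow\mathbf C\langle w\rangle\,,\qquad
\eta(f)\equiv f+\epsilon\,x\,\frac{df}{dx}\,w \bmod w^2\,.$$
The congruence holds because the coefficient of $w$ is a $k$-derivation of the
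\'etale $k[x]$-algebra $R_E$ which sends $x$ to $\epsilon x$.

Let $f\in R_E$ be non-zero. It satisfies its characteristic equation
$f^l+c_1f^{l-1}+\dots+c_l=0$, where $c_i\in k[x]$ and
$\ord(c_i)\geqslant i\ord(f)$. Since $\ord(\eta(c_i))=\ord(c_i)$, applying
$\eta$ to this equation gives $\ord(\eta(f))\geqslant\ord(f)$. Looking at the
coefficient of $w$, we get
\begin{equation} \label{E4.5}
\ord(df/dx)\geqslant\ord(f)+1-v_0\,.
\end{equation}

By the Riemann-Roch theorem we can choose $f$ whose pole at $\infty$ has order
prime to $p$. If $\pi$ is a uniformizer of $E$ then
$\ord(df/d\pi)=\ord(f)-1/e_E$ and $\ord(dx/d\pi)=d_E-2$. Now \eqref{E4.5} gives
$d_E\leqslant 1+v_0-1/e_E$. This proves the upper bound in \eqref{E4.2}.

\subsection{End of the proof} \label{S4.6}

For $x=0$ the equations \eqref{E4.1} become $y_n^Q=y_n$. So the point $x=0$
splits completely in every $R_E$. Hence $k_E=k$ and $L/\cK$ is totally
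ramified. It is non-trivial by \eqref{E4.3}, and $\Gamma$ is torsion-free. So
by Lemma \ref{L1.2}\,b) it is infinite and $d(L/\cK)>2$.

The homomorphism $\Nrd\circ\rho$ cuts out a totally ramified abelian extension
with bounded ramification. By class field theory such an extension is finite.
Its Galois group lies in the torsion-free group $1+z\F_q[[z]]$, so it is
trivial. Thus $\Gamma\subset\SL_1(D)$, and Theorem \ref{T4.1} follows. \qed

\begin{remark}
If $N=2$ then $X_{E_1}$ is the projective line, and for a suitable choice of
$y_2$ the curve $X_{E_2}$ is the Hermitian curve $y_2^q+y_2=y_1^{q+1}$. In this
case the zero divisors of Sect.\,\ref{S3.4} lift the words of a self-orthogonal
Hermitian code.
\end{remark}

\section{Linear pro-$p$ groups} \label{S5}

\subsection{Open subgroups of $\SL_1(D)$} \label{S5.1}

\begin{Thm} \label{T5.1}
Let $D$ be a central division algebra of degree $N\geqslant 2$ over
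$\F_q((z))$. Let $\Delta$ be any open pro-$p$ subgroup of $\SL_1(D)$ and let
$k=\F_{q^N}$.

{\rm a)} The ring $\F_p[[\Delta]]$ embeds in no left or right Noetherian ring,
and it has non-zero elements of arbitrarily small rank.

{\rm b)} If $(q,N)\ne(2,2),(2,3)$ then $k[[\Delta]]$ has zero divisors.

{\rm c)} If $(q,N)\ne(2,2),(2,3),(3,2)$ then there is $a\in W(k)[[\Delta]]$
such that
$$0<\liminf_U\,\rk_U(a)\leqslant\limsup_U\,\rk_U(a)\leqslant 2/3\,.$$
\end{Thm}

\begin{proof}
Apply Theorem \ref{T4.1} with $j=\lfloor N/2\rfloor$. We obtain a closed
subgroup $\Gamma=\Gal(L/\cK)$ of $\Delta$. By \eqref{E4.2},
$d(L/\cK)\leqslant 3$ under the assumption of b), and
$d(L/\cK)\leqslant 2+2/3$ under the assumption of c). Theorems \ref{T3.1} and
\ref{T3.2} give all three statements for $\Gamma$. They pass to $\Delta$ by the
inclusion of Iwasawa algebras and Lemma \ref{L1.1}\,b).
\end{proof}

\subsection{The main result} \label{S5.2}

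\begin{Thm} \label{T5.2}
Let $F$ be a local field and let $\Gamma\subset\GL_n(F)$ be a closed finitely
generated torsion-free pro-$p$ subgroup. The following conditions are
equivalent:

{\rm a)} $\Gamma$ is $p$-adic analytic;

{\rm b)} the ranks of all matrices over $\F_p[[\Gamma]]$ are integers;

{\rm c)} the ranks of the non-zero elements of $\F_p[[\Gamma]]$ are bounded
away from $0$;

{\rm d)} $\F_p[[\Gamma]]$ embeds in a skew field.

\noindent If $p>2$ they are also equivalent to the condition:

{\rm e)} $k[[\Gamma]]$ has no zero divisors for every finite field $k$ of
characteristic $p$.

\noindent If $\operatorname{char}F=p$ then {\rm a)} holds if and only if
$\Gamma$ is virtually abelian.
\end{Thm}

We use the following part of \cite[Main Theorem 0.2]{Pi}. Let $G_1,\dots,G_l$
be connected absolutely simple adjoint groups over $F$, with simply connected
covers $\widetilde G_i$. Let $\bar\Gamma$ be a compact subgroup of
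$\prod_iG_i(F)$ whose image in each $G_i$ is Zariski dense. Let
$\bar\Gamma'\subset\prod_i\widetilde G_i(F)$ be the closed subgroup generated
by the canonical lifts of the commutators of elements of $\bar\Gamma$. Then
there are:

--- a closed subring $F_0\subset F^l$ which is a product of local fields and
over which $F^l$ is finite;

--- a fibrewise absolutely almost simple simply connected group $\widetilde H$
over $F_0$;

--- an isogeny from $\widetilde H\times_{F_0}F^l$ to the group over $F^l$ with
fibres $\widetilde G_i$,

\noindent such that $\bar\Gamma'$ is the image of an open subgroup of
$\widetilde H(F_0)$.

\begin{Lem} \label{L5.3}
Let $\operatorname{char}F=p$ and let $\Gamma\subset\GL_n(F)$ be a closed
torsion-free pro-$p$ subgroup which is not virtually abelian. Then $\Gamma$ has
a closed subgroup isomorphic to an open subgroup of $\SL_1(D)$, where $D$ is a
central division algebra of degree $\geqslant 2$ over a local field of
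characteristic $p$.
\end{Lem}

\begin{proof}
After a finite extension of $F$, the composition factors of the
$\Gamma$-module $F^n$ are absolutely irreducible. An element acting trivially
on all of them is unipotent, so it has finite order and equals $1$. We may
therefore replace $F^n$ by the sum of these factors. Then the identity
component $G$ of the Zariski closure of $\Gamma$ is reductive. Replace $\Gamma$
by its open subgroup $\Gamma\cap G(F)$ and enlarge $F$ so that $G$ splits.

Since $\Gamma$ is not abelian, $G$ is not a torus. So its adjoint group is a
product $G_1\times\dots\times G_l$ with $l\geqslant 1$. Apply Pink's theorem to
the image $\bar\Gamma$ of $\Gamma$ in this product. The natural map
$\prod_i\widetilde G_i\to G$ has finite kernel. It sends the lifted commutators
to commutators of elements of $\Gamma$, so it sends $\bar\Gamma'$ into
$\Gamma$. We obtain a continuous homomorphism with finite kernel from an open
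subgroup of $\widetilde H(F_0)$ to $\Gamma$. Restrict it to a small compact
open subgroup of one factor $\widetilde H_1(F_1)$ of $\widetilde H(F_0)$. This
restriction is injective.

If $\widetilde H_1$ were isotropic over $F_1$, it would contain the additive
group. Every open subgroup of $\widetilde H_1(F_1)$ would then have elements of
order $p$, which is impossible. So $\widetilde H_1$ is anisotropic. An
anisotropic absolutely almost simple simply connected group over a local field
has the form $\SL_1(D)$, cf.\ \cite[Sect.\,4]{BT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5.2}]
Suppose a) holds. Then $k[[\Gamma]]$ is a Noetherian ring without zero divisors
for every finite $k$ of characteristic $p$, cf.\ \cite[Theorem C]{AB}. This
gives d) and e). By Harris's theorem, $\rk(A)$ is the rank of $A$ over the skew
field of fractions of $\F_p[[\Gamma]]$, cf.\ \cite{Hr} and
\cite[Theorem 2.1]{BLLS}. This gives b), and b) implies c) by Lemma
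\ref{L1.1}\,a).

Condition a) holds if $\operatorname{char}F=0$. It also holds if $\Gamma$ is
virtually abelian, since $\Gamma$ is finitely generated. In the remaining case,
by Lemma \ref{L5.3}, $\Gamma$ contains a group $\Delta$ as in Theorem
\ref{T5.1}. By that theorem and Lemma \ref{L1.1}\,b), conditions b), c) and d)
fail, and so does e) if $p>2$. By the first paragraph, a) then fails as well.
\end{proof}

\begin{remark}
For $p\geqslant 5$ the same argument shows that Theorem \ref{T5.1}\,c) holds,
with a suitable $k$, for every non-analytic group $\Gamma$ in Theorem
\ref{T5.2}. So for all these groups the integrality of ranks also fails with
coefficients of characteristic $0$.
\end{remark}

\subsection{Zero divisors over the prime field} \label{S5.3}

\begin{Lem} \label{L5.4}
If $k[[\Gamma]]$ has zero divisors and $n=[k:\F_p]$ then so does
$\F_p[[\Gamma^n]]$, where $\Gamma^n$ is the direct product of $n$ copies of
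$\Gamma$.
\end{Lem}

\begin{proof}
Let $ab=0$ with $a,b\ne 0$. Let $\phi$ be a generator of $\Gal(k/\F_p)$, acting
on the coefficients. Consider the non-zero elements
$$\tilde a=a\otimes a\otimes\dots\otimes a\,,\qquad
\tilde b=b\otimes\phi(b)\otimes\dots\otimes\phi^{n-1}(b)$$
of $k[[\Gamma^n]]$. For all $i$ and $i'$, one of the tensor factors of
$\phi^i(\tilde a)\,\phi^{i'}(\tilde b)$ is $\phi^i(ab)=0$. The coordinates of
$\tilde a$ and $\tilde b$ with respect to an $\F_p$-basis of $k$ are $k$-linear
combinations of their conjugates. So any coordinate of $\tilde a$, multiplied
by any coordinate of $\tilde b$, gives $0$.
\end{proof}

\begin{Cor} \label{C5.5}
Let $p\geqslant 5$, let $D$ be the quaternion division algebra over
$\F_p((z))$ and let $\Delta=\SL_1(D)\cap(1+\Pi\cO_D)$. Then $\Delta$ is a
finitely presented torsion-free linear pro-$p$ group. The Atiyah conjecture
fails for all its open subgroups, and both $\F_{p^2}[[\Delta]]$ and
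$\F_p[[\Delta\times\Delta]]$ have zero divisors.
\end{Cor}

\begin{proof}
Finite presentability is Ershov's theorem \cite{Er}, which we use nowhere else.
The other statements follow from Theorem \ref{T5.1} and Lemma \ref{L5.4}.
\end{proof}

\begin{remark}
Our construction of zero divisors needs $d(L/\cK)\leqslant 3$. For this reason
we do not know whether $k[[\cG/\cG^{(v)}]]$ has zero divisors when $v>2$. For
the same reason condition e) of Theorem \ref{T5.2} is not settled for $p=2$;
the only missing cases are the division algebras of degree $2$ and $3$ over
$\F_2((z))$. We also do not decide whether $\F_p[[\Delta]]$ or $\Z_p[[\Delta]]$
has zero divisors for the group $\Delta$ of Corollary \ref{C5.5}.
\end{remark}

\end{document}
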